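# The honeycomb problem on the sphere: the cube, the prism, and Fejes Tóth's bound without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fejes Tóth's lower bound for the length of a partition of the sphere into $N$ equal areas, for every $N\ge4$, with no convexity or connectedness assumption. The case $N=12$ is Hales's dodecahedral theorem. The case $N=6$ proves the conjecture that the cubical partition is optimal. We also solve the case $N=5$, where the unique minimizer is a triangular prism with curved edges. The proofs are not computer-assisted.

## 1. Introduction

A *partition* of the unit sphere $S^2$ is a finite family of disjoint measurable *cells* $\Omega_i$ covering $S^2$, taken up to null sets. Its *length* is $L=\frac12\sum_i\operatorname{Per}(\Omega_i)$. Cells need not be connected. The spherical honeycomb problem asks for the shortest partition into $N$ cells of equal area.

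### Previous results

The problem was solved for $N=2$ by Bernstein [3], for $N=3$ by Masters [11], for $N=12$ by Hales [8] using interval arithmetic, and for $N=4$ by Engelstein [5]. The recent solution of the spherical multi-bubble conjecture (see Wang [18], following Milman and Neeman [13]) covers at most four cells on $S^2$. The cube, $N=6$, was the one regular case left as a conjecture [5, 8]. Cox and Flikkema [4] computed numerical candidates for $N\le 32$.

For partitions into $N$ *convex* cells of equal area, L. Fejes Tóth [6] proved that $L\ge\Lambda(N)$, where
$$\Lambda(N)=6(N-2)\arccos\Big(\frac2{\sqrt3}\cos\frac{\pi N}{6(N-2)}\Big).$$
Without convexity, the general results I know of are the isoperimetric bound $L\ge2\pi\sqrt{N-1}$ (see [5]) and the leading-order asymptotics of the minimum as $N\to\infty$ [12].

### New results

**Theorem 1.** *Let $N\ge4$ be a real number. Every partition of $S^2$ into cells of area at most $4\pi/N$ has length at least $\Lambda(N)$. Equality holds exactly when $N=4$, $6$ or $12$ and the partition is the regular tetrahedral, cubical or dodecahedral one, respectively.*

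In particular, **the cubical partition, of length $12\arccos\frac13$, is the unique shortest partition of the sphere into six equal areas**, up to isometry. Theorem 1 contains the main theorems of [8] and [5], and its proof uses neither.

To describe the minimizer for $N=5$, identify $S^2$ with $\mathbb C\cup\{\infty\}$, with metric $2|dz|/(1+|z|^2)$. For $0<t<1$ let $P_t$ be the network consisting of:

- the boundary of the Euclidean Reuleaux triangle with vertices $te^{2\pi ij/3}$, $j=0,1,2$;
- its image under $z\mapsto1/\bar z$;
- the three radial segments $[t,1/t]\,e^{2\pi ij/3}$.

This network has two triangular and three quadrilateral faces. Exactly one value $t=t_*$ makes their areas equal (see §6).

**Theorem 2.** *Up to isometry, $P_{t_*}$ is the unique shortest partition of $S^2$ into five equal areas.*

Its length is approximately $13.430$. This appears to be the first solved case in which the cells are not congruent regular polygons. Such cases were Hales's stated motivation in [8].

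### Method

From Hales [7, 8] we take the overall scheme: prove an inequality for each face, with correction terms that cancel by Euler's formula and by antisymmetry across edges. Truncating areas at the target value and deleting edges also come from his work.

The new ingredient is a weight on oriented edges, defined by lifting them to the Hopf fibration. The weight is a travel time in Zermelo's navigation problem on $S^3$, with wind along the fibres. The associated metrics go back to Katok; see [2]. The triangle inequality bounds the total weight around a face from below (§2), and a calibration bounds the two weights of an edge from above (§3). A penalized minimization problem deals with disconnected cells (§§4–5).

### Notation

Put
$$A_0=\frac{4\pi}N,\qquad \nu=1-\frac2N\in[\tfrac12,1),\qquad \omega=\sqrt{1-\nu^2}=\frac{2\sqrt{N-1}}N,\qquad s_0=\frac{\pi}{6\nu}.$$
By the isoperimetric inequality, a set of area $A$ has perimeter at least $B(A)=\sqrt{A(4\pi-A)}$. Note that $B(A_0)=2\pi\omega$.

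## 2. Edge weights

Let $S^3\subset\mathbb C^2$ be the unit sphere, with Hermitian product $\langle\cdot,\cdot\rangle$ linear in the first variable, and distance $d(p,q)=\arccos\operatorname{Re}\langle p,q\rangle$. The Hopf map $S^3\to S^2$ has the great circles $\{e^{it}p\}$ as fibres. The horizontal space at $q$ is the complex line $q^\perp$. We use the following standard facts (see, for example, [16]).

- A curve of length $\ell$ in $S^2$ has horizontal lifts of length $\ell/2$. If the curve is a geodesic and a lift runs from $p$ to $q$, then $\langle q,p\rangle=\cos(\ell/2)$.
- If $p,q$ lie over points at distance $2h$, then $|\langle p,q\rangle|=\cos h$.
- With a suitable orientation of $S^2$, the horizontal lift of the positively oriented boundary of a topological disc of area $A$, started at $p$, ends at $e^{iA/2}p$.

For $p,q\in S^3$, define $\sigma(p,q)$ as the solution $\sigma\in[0,\pi]$ of
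$$\sigma=d(p,e^{i\nu\sigma}q).$$
The function $t\mapsto t-d(p,e^{i\nu t}q)$ increases at rate at least $1-\nu$. So the solution exists, is unique, and depends continuously on $(p,q)$.

If $e$ is an oriented arc in $S^2$ with a horizontal lift from $p$ to $q$, put $\sigma_e=\sigma(p,q)$. This does not depend on the lift. The reversed arc $\bar e$ has weight $\sigma_{\bar e}=\sigma(q,p)$.

**Lemma 3.** *Let a disc of area $aA_0$ have positively oriented boundary made of arcs $e_1,\dots,e_n$, and let $S=\sum_j\sigma_{e_j}$.*

*(a) We have $S\ge\pi\min\big(a,\frac{N-a}{N-1}\big)$.*

*(b) Suppose that $a\le1$, that $S<\pi$, and that two of the vertices are at distance $2h$. Then $h<\pi/2$ and*
$$(\pi-S)(\sec h-\nu)\le\pi(1-\nu)(1-a).$$

*Proof.* Lift the boundary horizontally, with successive vertices $p_0,\dots,p_n$. Put $x_0=p_0$ and $x_j=e^{i\nu(\sigma_{e_1}+\dots+\sigma_{e_j})}p_j$. Then $d(x_{j-1},x_j)=\sigma_{e_j}$ and $x_n=e^{i\phi}x_0$, where
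$$\phi=\nu S+\pi(1-\nu)a.$$
The triangle inequality gives $S\ge\min(\phi,2\pi-\phi)$. Solving for $S$ gives (a).

In (b) we have $0<\phi<\pi$. We may assume that the two vertices lie under $x_0$ and $x_j$. Write
$$\langle x_j,x_0\rangle=e^{i(\phi/2+t)}\cos h,\qquad d(x_0,x_j)=m+\delta,\qquad d(x_j,x_n)=m-\delta .$$
Then $\phi/2\le m\le S/2<\pi/2$ and $|\delta|\le m$. Also $\cos(m\pm\delta)=\cos h\cos(\phi/2\pm t)$, so
$$\cos m\cos\delta=\cos h\cos\tfrac\phi2\cos t,\qquad \sin m\sin\delta=\cos h\sin\tfrac\phi2\sin t .$$
The second identity gives $|\sin\delta|\le|\sin t|$. The first then gives $\cos m\le\cos h\cos\frac\phi2$. By concavity of the sine,
$$\sin\frac{\pi-S}2\le\cos h\,\sin\frac{\pi-\phi}2\le\sin\Big(\frac{\pi-\phi}2\cos h\Big).$$
Hence $0<\pi-S\le(\pi-\phi)\cos h$. Now substitute $\pi-\phi=\nu(\pi-S)+\pi(1-\nu)(1-a)$. ∎

**Lemma 4.** *If $e$ is an embedded circular arc that is geodesic or turns left, then $\sigma_e\ge\sigma_{\bar e}$.*

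*Proof.* Let a lift run from $p$ to $q$, and put $z=\langle q,p\rangle$. If $e$ is geodesic, $z$ is real. Otherwise $e$, followed by its reversed chord, positively bounds a segment of some area $x\in(0,2\pi)$, and so $z=|z|e^{ix/2}$. In both cases $\operatorname{Im}z\ge0$. Therefore $d(p,e^{i\nu t}q)\ge d(q,e^{i\nu t}p)$ for $0\le t\le\pi$, which gives the claim. ∎

## 3. The edge inequality

For $0<s<\pi/(1+\nu)$ define
$$r(s)=\frac12\log\frac{(1+\nu)\sin((1-\nu)s)}{(1-\nu)\sin((1+\nu)s)} .$$
Since $x\cot x$ decreases on $(0,\pi)$, the function $r$ increases from $r(0)=0$.

For $0\le s\le s_0$ put
$$l(s)=\arccos\frac{\cos s}{\cos\nu s},\qquad g(s)=\frac{\cos\nu s}{\cosh r(s)} .$$
With $U=\sin((1+\nu)s)$ and $V=\sin((1-\nu)s)$, we have $\sin l=\sqrt{UV}/\cos\nu s$. Differentiating $\cos l$ gives
$$l'(s)=\frac{(1-\nu)U+(1+\nu)V}{2\sqrt{UV}\cos\nu s}=\frac{\omega}{g(s)}.$$
Thus $l$ is strictly convex. Define
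$$l_0=l(s_0),\qquad g_0=g(s_0),\qquad k=l'(s_0)=\frac\omega{g_0},\qquad \beta=s_0-\frac{l_0}k>0,\qquad \varepsilon=\frac{6\beta}\pi .$$
Then $\Lambda:=\Lambda(N)=6(N-2)l_0$, and $6(N-2)s_0=\pi N$.

We need three estimates, uniform in $N$:
$$\tanh r(s_0)\le\frac15,\qquad g_0\ge\sqrt{\frac{18}{25}}>0.8485,\qquad \varepsilon<\frac{0.11}\nu\le0.22. \tag{1}$$
To prove them, write $\operatorname{sinc}x=\sin x/x$, so that
$$e^{2r(s_0)}=\frac{\operatorname{sinc}(s_0-\pi/6)}{\operatorname{sinc}(s_0+\pi/6)}.$$
This increases with $s_0$, because $\log\operatorname{sinc}$ is concave. As $s_0\le\pi/3$, it is at most $3/2$. The first two estimates follow. Next,
$$\frac{l_0}k\ge g_0\int_0^{s_0}\sec\nu s\,ds=\frac{g_0\log3}{2\nu},$$
so $\nu\varepsilon\le1-\frac{3\log3}\pi g_0<0.11$.

**Proposition 5.** *Every smooth embedded arc $e$ of length $\ell$ satisfies*
$$\frac{\sigma_e+\sigma_{\bar e}}2\le\frac{\ell}{2k}+\beta .$$
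*Equality implies that $e$ is a geodesic arc of length $2l_0$.*

*Proof.* Fix the initial point $p$ of a lift of $e$. Consider the functions of $q\in S^3$
$$\sigma_+=\sigma(p,q),\qquad\sigma_-=\sigma(q,p),\qquad s=\tfrac12(\sigma_++\sigma_-).$$
They vanish at $p$. Off the fibre of $p$ they are smooth, by the implicit function theorem. We bound the horizontal gradient $\nabla_Hs$ there.

**Step 1: a spherical triangle.** Put $p_\pm=e^{\mp i\nu\sigma_\pm}p$. Then $d(p_\pm,q)=\sigma_\pm$ and $p_-=e^{2i\nu s}p_+$. We have
$$2s=\pi-d(-p_+,q)+d(p_-,q)\le\pi+|\pi-2\nu s| .$$
Since $\nu<1$, this forces $2\nu s<\pi$. So $p_+,p_-,q$ form a nondegenerate spherical triangle with sides $\sigma_+,\sigma_-$ and a base of length $2\nu s$ along the fibre. Its semiperimeter $(1+\nu)s$ is less than $\pi$.

Let $\alpha_\pm$ be the angle at $p_\pm$. The half-angle formulas give
$$\tan\frac{\alpha_+}2\tan\frac{\alpha_-}2=\frac{\sin((1-\nu)s)}{\sin((1+\nu)s)} .$$
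Define $r_\pm$ by $e^{r_\pm}=\sqrt{\frac{1+\nu}{1-\nu}}\tan\frac{\alpha_\pm}2$. Then
$$r_++r_-=2r(s). \tag{2}$$

**Step 2: the gradient.** Let $n_\pm=(q\cos\sigma_\pm-p_\pm)/\sin\sigma_\pm$ be the unit vector at $q$ pointing away from $p_\pm$. As $\sigma_\pm$ increases, $p_\pm$ moves along the fibre away from the base, at speed $\nu$. The first variation of distance gives
$$\nabla\sigma_\pm=\frac{n_\pm}{1-\nu\cos\alpha_\pm}.$$

Let $\Pi$ be the complex-linear orthogonal projection onto $q^\perp$. Then $\Pi n_\pm=-\Pi p_\pm/\sin\sigma_\pm$, so these two vectors make the angle $2\nu s$. Moreover $|\Pi p_\pm|=\sqrt{1-|\langle p,q\rangle|^2}$ is the sine of the altitude from $q$, which is $\sin\sigma_\pm\sin\alpha_\pm$. Hence
$$|\nabla_H\sigma_\pm|=\frac{\sin\alpha_\pm}{1-\nu\cos\alpha_\pm}=\frac{\operatorname{sech}r_\pm}{\omega}.$$
It follows that $\omega^2|\nabla_Hs|^2=G(r_+,r_-,\nu s)$, where
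$$G(r_+,r_-,\theta)=\tfrac14\big(\operatorname{sech}^2r_++\operatorname{sech}^2r_-+2\operatorname{sech}r_+\operatorname{sech}r_-\cos2\theta\big).$$

**Step 3: the bound.** With $y=\sinh^2\eta$, the addition formulas give
$$G(r+\eta,r-\eta,\theta)=\frac{\cos^2\theta}{\cosh^2r}\cdot\frac{1+y(1+\tan^2\theta\tanh^2r)}{(1+y\operatorname{sech}^2r)^2}. \tag{3}$$
Suppose $0\le\theta\le\pi/6$ and $0\le r\le r(s_0)$. By (1),
$$1+\tan^2\theta\tanh^2r\le\tfrac{76}{75}<\tfrac{48}{25}\le2\operatorname{sech}^2r .$$
So the last factor in (3) is at most $1$, with equality only for $\eta=0$. By (2),
$$\omega|\nabla_Hs|\le g(s)\qquad\text{when } s\le s_0,$$
with equality only if $\alpha_+=\alpha_-$.

Now suppose $s>s_0$, so that $\pi/6<\nu s<\pi/2$. Replacing $\nu s$ by $\pi/6$ strictly increases $G$. Next, move the positive members of $\{r_+,r_-\}$ toward $0$ until the sum $r_++r_-$ equals $2r(s_0)$. This increases $G$ again. By (3),
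$$\omega|\nabla_Hs|<g_0\qquad\text{when }s>s_0 .$$

**Step 4: integration.** Let $\Psi$ equal $l$ on $[0,s_0]$, and continue it along its tangent line for $s>s_0$. We have shown that $|\nabla_H(\Psi\circ s)|\le1$ off the fibre of $p$. The lift of $e$ is horizontal, has length $\ell/2$, and meets that fibre only at $p$. At its endpoint $q$, therefore,
$$\ell/2\ge\Psi(s)\ge l_0+k(s-s_0).$$
This is the stated inequality.

If equality holds, then $s\ge s_0$ at $q$, and by continuity $|\nabla_H(\Psi\circ s)|=1$ at $q$. Step 3 then gives $\sigma_+=\sigma_-=s_0$, and hence $\ell=2l_0$. The two equations $\operatorname{Re}(e^{\pm i\pi/6}\langle q,p\rangle)=\cos s_0$ give $\langle q,p\rangle=\cos l_0$. So the endpoints of $e$ are at distance $\ell$, and $e$ is geodesic. ∎

## 4. A penalized problem

We use the standard regularity theorem: see Almgren [1] and Morgan [14, Theorem 2.3 and Corollary 3.3], and also [5, §2] and [9, Chapter 30].

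> A partition of $S^2$ that is shortest for its own cell areas is bounded by a finite network of circular or geodesic arcs. These meet only in threes, at $120^\circ$, and the three signed curvatures at each vertex sum to zero.

A *face* is a component of the complement of the network. The curvature $\kappa$ of an edge, seen from a face or cell, is positive when the edge bulges outward. For a disc face $F$ with $n$ vertices and area $A$, the Gauss–Bonnet formula reads
$$A+\int_{\partial F}\kappa=\frac{(6-n)\pi}3. \tag{4}$$
We write $L_F$ for the perimeter of $F$. Call a cell or face *small* if its area is less than $A_0$, and *large* if it is greater.

For a partition with any finite number of cells, put
$$E=L+\mu\sum_i(|\Omega_i|-A_0)_+,\qquad\mu=\frac6{5\omega}.$$

**Lemma 6.** *The functional $E$ attains its minimum. Splitting the cells of a minimizer into faces gives a minimizer with the same network. For this minimizer, one of the following holds.*

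*(i) The network is empty or a single circle, and $E\ge\frac65\pi N\omega>\Lambda$.*

*(ii) The network is a connected cubic graph without bridges, and every face is a disc with at least two vertices. Every edge has $|\kappa|\le\mu$. Seen from a small face $\kappa\ge0$, and seen from a large face $\kappa\le0$. An edge between a small and a large face has $|\kappa|=\mu$.*

*Proof.* First allow at most $M$ cells. A minimizer exists by BV compactness, and it has $L\le E\le4\pi\mu$. It is shortest for its own areas, so the regularity theorem applies.

The network has no bridge, because each edge separates different cells. It is also connected. Otherwise some face has two complementary discs, and we can rotate one of them, with its contents, until it first touches another. This preserves areas, does not increase length, and produces a minimizer violating the regularity theorem. So if there are vertices, every face is a disc with at least two of them.

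Take an edge between $\Omega_i$ and $\Omega_j$, with curvature $\kappa$ seen from $\Omega_i$. Deforming it to transfer area $\delta>0$ from $\Omega_i$ to $\Omega_j$ changes the length by $-\kappa\delta+o(\delta)$. Minimality gives
$$\kappa\le\mu\big(\mathbf 1_{|\Omega_j|\ge A_0}-\mathbf 1_{|\Omega_i|>A_0}\big).$$
Together with the same inequality for $(j,i)$, this proves the curvature assertions in (ii), with cells in place of faces.

Suppose there are vertices. By (4), every face $F$ of a small cell has $n\le5$, and so $|F|+\mu L_F\ge\pi/3$. The sum of $|F|+\mu L_F$ over all faces is at most $4\pi+8\pi\mu^2$. Also, at most $N$ cells are not small. Hence the number of nonempty cells is bounded independently of $M$, and $E$ attains its minimum over all finite partitions.

Splitting cells into faces does not increase $E$. Everything above therefore applies with the faces as cells.

It remains to prove the estimate in (i). Let the two areas be $A\in[0,2\pi]$ and $4\pi-A$, and put $A'=\min(A,A_0)$. Then $B(A)\ge A'\sqrt{N-1}\ge\mu A'$. Hence
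$$E=B(A)+\mu(4\pi-A_0-A')\ge\mu(4\pi-A_0)=\tfrac65\pi N\omega .$$
On the other hand, $\Lambda<6(N-2)ks_0=\pi N\omega/g_0$, and $1/g_0<6/5$ by (1). ∎

## 5. Proof of Theorem 1

Take a minimizer as in Lemma 6(ii), with $K$ faces and hence $3K-6$ edges. For an oriented edge $e$ of length $\ell_e$, define
$$w_e=\frac{\ell_e}{2k}+\beta+\frac{\sigma_e-\sigma_{\bar e}}2 .$$
By Proposition 5, $w_e\ge\sigma_e$. For a face $F$ of area $A=aA_0$, with positively oriented boundary, define
$$D_F=\sum_{e\subset\partial F}w_e-\pi a-6\beta(1-a)+\frac\mu k(A-A_0)_+ .$$
Since $\sum_Fa=N$ and $w_e+w_{\bar e}=\ell_e/k+2\beta$, we get
$$\sum_FD_F=\frac Ek+2\beta(3K-6)-\pi N-6\beta(K-N)=\frac{E-\Lambda}k . \tag{5}$$

**Proposition 7.** *Every face has $D_F\ge0$. Equality implies that $a=1$ and that $w_e=\sigma_e$ for all edges of $F$.*

*Proof.* Let $F$ have $n$ vertices, and let $S=\sum_{e\subset\partial F}\sigma_e$.

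**Case 1: $a\ge1$.** Lemma 3(a) gives $S/\pi\ge1-\frac{a-1}{N-1}$. Also $\frac{\mu A_0}{\pi k}=\frac65g_0\frac N{N-1}$. Therefore
$$D_F\ge\sum_{e\subset\partial F}(w_e-\sigma_e)+\pi(a-1)\Big[\varepsilon+\Big(\frac65g_0-1\Big)\frac N{N-1}\Big].$$
The bracket is positive by (1).

In the remaining cases $F$ is small. It has $\kappa\ge0$ and angles of $120^\circ$, so it is convex, and $2\le n\le5$ by (4). We show that $D_F>0$.

**Case 2: $a\le2/3$.** By Lemma 4, every small face satisfies
$$D_F\ge\frac{L_F}{2k}-(\pi-6\beta)a-(6-n)\beta. \tag{6}$$
Put $u=L_F/(2\pi\omega)$. The isoperimetric inequality gives $u^2\ge a\frac{N-a}{N-1}\ge a$. Inequality (6) becomes
$$\frac{D_F}\pi\ge g_0u-Z,\qquad Z=(1-\varepsilon)a+\varepsilon\Big(1-\frac n6\Big).$$

Suppose $u\le\frac12$. By (4), $1-\frac n6\le\frac{A+\mu L_F}{2\pi}\le a+\frac65u$. Hence $Z\le u^2+0.264\,u<g_0u$.

Suppose $u\ge\frac12$. Using $1-\frac n6\le\frac23$, $a\le\frac23$ and $\varepsilon\le0.22$, we get
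$$Z\le0.78\min(u^2,\tfrac23)+0.147<0.848\,u<g_0u .$$
By convexity, the middle inequality need only be checked at $u=\frac12$ and $u=\sqrt{2/3}$.

**Case 3: $2/3<a<1$.** It suffices to show that
$$\pi-S<\pi(1-\varepsilon)(1-a). \tag{7}$$
We may assume $S<\pi$. Let $2h$ be the largest distance between two vertices of $F$. By Lemma 3(b), $2h<\pi$. Put $\tau=\tan(h/2)$. Since $\sec h-1\ge2\tau^2=(1-\nu)N\tau^2$, Lemma 3(b) gives
$$\pi-S\le\frac{\pi(1-a)}{1+N\tau^2}.$$
So (7) will follow from
$$N\tau^2>\frac\varepsilon{1-\varepsilon}. \tag{8}$$

Let $\gamma_e$ be the angle between an edge $e$ and its chord, and let $x_e$ be the area of the segment between them. Gauss–Bonnet gives $2\gamma_e=x_e+\kappa_e\ell_e$. The segments lie in $F$ and have disjoint interiors. So (4) gives
$$\sum_e\gamma_e\le\theta_n:=\frac{(6-n)\pi}6 .$$

Project stereographically onto the tangent plane at the midpoint of the chord of $e$. This map is conformal and does not decrease lengths. It takes the chord to a straight segment of length at most $4\tau$, and $e$ to a circular arc over that segment. Hence $\ell_e\le4\tau\gamma_e/\sin\gamma_e$, where the ratio is read as $1$ if $\gamma_e=0$. The function $\gamma/\sin\gamma$ is increasing and convex on $[0,\pi)$, so
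$$L_F\le4\tau C_n,\qquad C_n=n-1+\frac{\theta_n}{\sin\theta_n}.$$

On the other hand, $L_F^2\ge A(4\pi-A)$. Here $A>8\pi/(3N)$ by assumption, and $4\pi-A\ge(6+n)\pi/3$ by (4). Therefore
$$N\tau^2>\frac{\pi^2(6+n)}{18\,C_n^2}.$$

| $n$ | 2 | 3 | 4 | 5 |
|---|---|---|---|---|
| $C_n$ is less than | 3.42 | 3.58 | 4.21 | 5.05 |
| $N\tau^2$ is greater than | 0.37 | 0.38 | 0.30 | 0.23 |

By (1), $\varepsilon/(1-\varepsilon)<0.29$. This proves (8) for $n\le4$.

If $n=5$, then $8\pi/(3N)<A\le\pi/3$, so $N>8$ and $\nu>3/4$. By (1), $\varepsilon<0.15$, so $\varepsilon/(1-\varepsilon)<0.18$. Again (8) holds. ∎

Lemma 6, identity (5) and Proposition 7 show that $E\ge\Lambda$ for every partition. If all cells have area at most $A_0$, then $E=L$, so $L\ge\Lambda$.

Suppose such a partition has $L=\Lambda$. It then minimizes $E$, and every $D_F$ vanishes. By Proposition 7 every face has area $A_0$, so the cells are the faces. By Proposition 5 every edge is a geodesic arc of length $2l_0$. The faces are thus congruent regular polygons with angles of $120^\circ$. By (4) they have $n=6-12/N$ sides. Hence $(N,n)$ is $(4,3)$, $(6,4)$ or $(12,5)$, and the partition is the corresponding regular one.

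Conversely, a regular $n$-gon with angles of $120^\circ$ has side $2\arccos(\frac2{\sqrt3}\cos\frac\pi n)$. So these three partitions have length $\Lambda$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Now $N=5$, so $A_0=4\pi/5$, $\nu=3/5$, $\mu=3/2$ and $s_0=5\pi/18$. The constants of §3 are
$$l_0=0.73440\ldots,\qquad k=0.93626\ldots,\qquad k\beta=0.08263\ldots,\qquad\Lambda=13.219\ldots$$
We show that the network of every minimizer of $E$ is congruent to $P_{t_*}$. This suffices, because $E=L$ on partitions into five equal areas.

### Step 1: an upper bound

In $P_t$, the six edges of the triangles have curvature and length
$$\kappa=\frac{1-2t^2}{2\sqrt3\,t},\qquad \ell=\int_{-\pi/6}^{\pi/6}\frac{2\sqrt3\,t\,d\theta}{1+4t^2-2\sqrt3\,t^2\cos\theta}=\frac{2}{\sqrt{1+\kappa^2}}\arccos\frac{\sqrt3}{2(1+t^2)} .$$
The three radial edges have length $\ell'=2\arcsin\frac{1-t^2}{1+t^2}$. By (4), each triangle has area $\pi-3\kappa\ell$.

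At $t^2=3/8$ we get $\kappa=1/\sqrt{72}$, $\ell=1.76668\ldots$ and $\ell'=0.94372\ldots$. The total length is less than $13.432$, and each triangle has area between $A_0$ and $A_0+0.004$. Thus
$$\min E<13.444<4.28\,\pi. \tag{9}$$
The triangles grow strictly with $t$, starting from area zero. So this computation also proves that $t_*$ exists and is unique.

Fix a minimizer of $E$ whose cells are its $K$ faces. Alternative (i) of Lemma 6 would give $E\ge4.8\pi$, so alternative (ii) holds.

### Step 2: there are five faces, each with area in $(3\pi/5,\pi)$

Put $f(A)=\frac12B(A)-A+\frac32(A-A_0)_+$. The isoperimetric inequality and (9) give
$$\sum_Ff(|F|)\le E-4\pi<0.28\,\pi. \tag{10}$$
The function $f$ is concave on $[0,A_0]$ and on $[A_0,4\pi]$. It has the following values, and in particular it is nonnegative.

| $A/\pi$ | 0 | 2/5 | 3/5 | 4/5 | 1 | 8/5 | 4 |
|---|---|---|---|---|---|---|---|
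| $f(A)/\pi$ | 0 | 0.2 | 0.1141… | 0 | 0.1660… | 0.579… | 0.8 |

We first show that a small face $F$, of area $A$, has $A>A_0/2$. Merge $F$ with the face across its longest edge. This saves length at least $B(A)/5$ and increases the penalty by at most $\frac32A$. By minimality $B(A)\le\frac{15}2A$, which gives $A>0.2$.

Next, $k(\pi-6\beta)<2.45<A_0$. So (5), (6) and Proposition 7 give
$$f(A)-4k\beta\le kD_F\le E-\Lambda<0.225 .$$
Hence $f(A)<0.56$. But $f(0.2)>0.58$ and $f(A_0/2)>0.62$. By concavity, $A>A_0/2$.

Now let
$$X=\sum_F(|F|-A_0)_+,\qquad Y=\sum_F(A_0-|F|)_+,$$
so that $Y-X=(K-5)A_0$.

On $[A_0/2,A_0]$ we have $f(A)\ge(A_0-A)/2$. So (10) gives $Y<0.56\pi<A_0$. A concave function vanishing at zero is subadditive, so the large faces contribute at least $f(A_0+X)$ to (10). By the table, $X<A_0$. Consequently $K=5$ and $X=Y$.

By subadditivity again,
$$f(A_0+X)+f(A_0-X)<0.28\,\pi .$$
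The left side is concave in $X$, and it exceeds $0.28\pi$ at $X=\pi/5$ and at $X=A_0$. Hence $X<\pi/5$, as required.

### Step 3: the network is a Möbius image of some $P_t$

A shortest partition contains no digon whose two outgoing edges are distinct (Quinn [17, Lemma 2.11]; see also [5, §2]). Indeed, such a digon could be slid along the circle carrying those edges until it created a forbidden singularity. Our bridgeless network is therefore a simple planar cubic graph with six vertices. The only such graph is the prism. Call its triangles $T_1,T_2$ and its quadrilaterals $Q_1,Q_2,Q_3$.

We use the known linear description of equilibrium foams and its Möbius invariance; compare [10, 13, 15]. Give $\mathbb R^3\times\mathbb R$ the Lorentz form $|c|^2-\kappa^2$. Its vectors $(c,\kappa)$ of norm $1$ correspond to the oriented circles $\{x\in S^2:c\cdot x+\kappa=0\}$. The identity component of the Lorentz group acts on these circles as the orientation-preserving Möbius group.

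Consider an edge between faces $F$ and $F'$. Let $\mathbf n$ be its unit normal pointing into $F'$, and $\kappa$ its curvature seen from $F$. The vector
$$\xi_{FF'}=(\mathbf n(x)-\kappa x,\ \kappa)$$
is constant along the edge, has norm $1$, and represents the circle carrying the edge. At each vertex the three vectors, taken cyclically, sum to zero by the regularity theorem. Since $S^2$ is simply connected, there are vectors $v_F$ with $\xi_{FF'}=v_F-v_{F'}$.

Normalize so that $v_{Q_1}+v_{Q_2}+v_{Q_3}=0$. These three vectors form a unit equilateral triangle in a positive definite plane $W$. Each $v_{T_j}$ is equidistant from them, so it lies in $W^\perp$.

Let $R$ be the identity on $W^\perp$ and the rotation $v_{Q_i}\mapsto v_{Q_{i+1}}$ on $W$. It acts as a Möbius map of order three that permutes the oriented circles of the edges. Its two fixed points correspond to the null lines in $W^\perp$. They therefore lie on all three circles separating the quadrilaterals.

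The vertex $T_jQ_iQ_{i+1}$ is one of the two common points of its three circles. It is singled out by the cyclic order of their normals, which is reversed at the other point. For fixed $j$ this order does not depend on $i$. So $R$ permutes the vertices. An oriented edge is determined by its endpoints and its oriented circle, so $R$ preserves the network.

Each $T_j$ is invariant under $R$ and so contains a fixed point, necessarily in its interior. After a Möbius change of coordinate we have $R(z)=e^{\pm2\pi i/3}z$, with $0\in T_1$ and $\infty\in T_2$. The edges between quadrilaterals are now radial segments. After a rotation and a dilation they are $[t,1/t]\,e^{2\pi ij/3}$. The other six edges are determined by their endpoints and the $120^\circ$ angles. Thus the network is $\Phi(P_t)$ for some Möbius map $\Phi$.

### Step 4: the areas are equal

In $P_t$, each face lies on one side of the circle carrying any one of its edges. To see this, note that the Reuleaux triangle is the intersection of three discs. Each quadrilateral is a $120^\circ$ sector with the two triangles removed, and within that sector the relevant disc coincides with the triangle. The same property therefore holds for $\Phi(P_t)$.

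Suppose there is a large face $F'$. Then there is also a small face $F$. Since $F'$ has $\kappa\le0$ and area less than $\pi$, formula (4) shows that it is not a triangle. So $F'$ is a quadrilateral, and it is adjacent to every other face.

By Lemma 6, the edge between $F$ and $F'$ has curvature $3/2$ seen from $F$. Hence $F$ lies in a cap of area $2\pi(1-3/\sqrt{13})<3\pi/5$. This contradicts Step 2. All five faces therefore have area $A_0$.

### Step 5: $\Phi$ is an isometry

The network $P_t$ is invariant under reflection in four circles: the unit circle and the three lines containing the radial edges. Each reflection exchanges two faces lying on opposite sides of its mirror. The same is true of $\Phi(P_t)$ and the images of these mirrors.

Inversion in a circle that is not a great circle strictly expands spherical area inside the smaller cap. Indeed, for $|z|<\rho<1$, the map $z\mapsto\rho^2/\bar z$ has spherical conformal factor
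$$\frac{\rho^2(1+|z|^2)}{|z|^2+\rho^4}>1 .$$
Since all faces have equal area, $\Phi$ must take all four mirrors to great circles.

Thus $\Phi(0)$ and $\Phi(\infty)$ are antipodal. After composing with an isometry we have $\Phi(z)=\lambda z$ with $\lambda>0$. The unit circle also goes to a great circle, so $\lambda=1$. Finally, equality of the areas gives $t=t_*$. This proves Theorem 2. ∎
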